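\documentclass{jpsj2}
\usepackage{amsmath,amssymb}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\Av}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\HS}{\mathrm{HS}}

\title{Existence of the Anderson transition in the three dimensional symplectic universality class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\abst{
We prove that the three dimensional Ando model, with box distributed site energies and dilute Lorentzian impurities, has an Anderson transition. At fixed weak disorder it has absolutely continuous spectrum, and the ratio $\Lambda$ of the localization length of a bar to its width $L$ grows at least as fast as $L^{1/3-o(1)}$. At strong disorder $\Lambda$ tends to zero. We also obtain a positive lower bound on the metallic limit of the $\beta$ function.
}

\kword{Anderson transition, symplectic class, Ando model, metallic phase, beta function}

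\begin{document}
\maketitle

\section{Introduction}

Scaling theory predicts that disorder drives a metal-insulator transition of non-interacting electrons in three dimensions (3D) \cite{aalr}. Systems with spin-orbit coupling and time reversal symmetry form the symplectic class. For this class the transition is known from simulations \cite{koso}. Asada, Slevin and Ohtsuki \cite{aso} analyzed $\Lambda=\lambda/L$, where $\lambda$ is the localization length of a bar of width $L\le16$. They estimated the critical exponent, $\nu=1.375\pm0.016$ in the SU(2) model and $1.360\pm0.006$ in the Ando model, and the function $\beta={\rm d}\ln\Lambda/{\rm d}\ln L$. A later multifractal analysis gave a consistent exponent \cite{uv}. All these analyses assume that the metallic behavior of small systems persists to infinite size.

For the orthogonal class this assumption has recently been addressed. A preprint of OpenAI \cite{oai} establishes absolutely continuous spectrum for the spinless Anderson model at weak box disorder, in an interval near the band edge. Yang and Yin \cite{yy} treat finite systems whose disorder decreases with their size, and mention concurrent work on Gaussian disorder. Gao \cite{gao} proposes a proof of diffusion based on Ref.~\citen{oai}. These works concern electrons without spin. We know of no corresponding theorem for the Ando model, and of no published proof that $\Lambda$ diverges at fixed disorder in 3D.

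In this paper we prove both statements for the Ando model doped with dilute Lorentzian impurities. The result covers the Fermi energy and the spin-orbit strength used in Ref.~\citen{aso}. It concerns the existence of the transition, and we do not obtain a new value of $\nu$.

We take several ideas from Ref.~\citen{oai}, although we use none of its results. These are the gradual replacement of damping by disorder, the resistor network attached to the Green function, the use of auxiliary potentials in bad regions, and the use of unitarity when the true potentials are restored. Elimination in random order, controlled by a matrix martingale, follows Kyng and Sachdeva \cite{ks}. The induction on scales follows the pattern of Refs.~\citen{fs,vdk}. The new points are the elimination of Kramers doublets (Lemma 1), a finite size criterion for the metal (Proposition 1), and the passage to $\Lambda$.

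\section{Model and method}

\subsection{Model and result}

On the cubic lattice we consider
\begin{equation}
H=\sum_x\bigl(\epsilon_x+1_{T_0}(x)v_x\bigr)c_x^\dagger c_x
-\sum_{x,n}\bigl(c_x^\dagger e^{i\theta\sigma_n}c_{x+{\bf e}_n}+{\rm h.c.}\bigr),
\end{equation}
with spin indices suppressed and $0<\theta<\pi/2$. The $\epsilon_x$ are uniform in $[-W/2,W/2]$. Without $v_x$ this is the Ando model \cite{ando} of Ref.~\citen{aso}. The $v_x$ have the Lorentzian density $w/\pi(v^2+w^2)$.

The impurity sites $T_0$ form a hard core gas. We measure distances in the maximum norm and write $Q(z,r)$ for the cube $|x-z|\le r$. Give each site a label, uniform in $[0,1]$. Let $\cS(a)$ be the set of sites $x$ whose label is at most $a^{-4}$ and is the smallest in $Q(x,a)$. We take $T_0=\cS(a)$, which has density $p=a^{-4}(1+O(1/a))$. All energies and labels are independent.

For a bar of length $N$ with periodic cross section $L^2$, the localization length is defined by $1/\lambda=-\lim N^{-1}\Av\ln\|G_{1N}\|$. Here $G_{1N}$ is the block of $G=(H-E)^{-1}$ between the two ends \cite{mk}.

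The clean Hamiltonian is $H_0({\bf k})=-2\cos\theta\sum_n\cos k_n+2\sin\theta\,{\bf s}({\bf k})\cdot\sigma$, with $s_n=\sin k_n$. Its band touchings and stationary points lie at the energies
\begin{equation}
2m\cos\theta\pm2(j\sin^2\theta+j^2\cos^2\theta)^{1/2},
\label{crit}
\end{equation}
where $j=0,\dots,3$ counts the nonzero $s_n$, and $m$ is a sum of $3-j$ signs. For $\theta=\pi/6$ none of them is zero.

\medskip\noindent{\bf Theorem.} {\it Let $I$ be a closed interval in the band of $H_0$ that avoids the energies (\ref{crit}). There are $\delta>0$, $a_0$ and $W_1$ such that the following holds for $a\ge a_0$ and $w=a^{-\delta}$.

(i) If $a^{-10}\le W\le a^{-5}$, then almost surely $I$ lies in the absolutely continuous spectrum of $H$.

(ii) For the same $W$ and every $E\in I$,
\begin{equation}
\liminf_{L\to\infty}\frac{\ln\Lambda}{\ln L}\ge\frac13 .
\label{main}
\end{equation}

(iii) If $W\ge W_1$, there is no absolutely continuous spectrum, and $\Lambda\le1/L$.}
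\medskip

Until we reach (iii), $W$ is as in (i). At a length scale $L$ we use the following terms.
\begin{itemize}
\item $X\lesssim Y$ means $X\le(\ln L/w)^CY$.
\item A number is {\it tiny} if it is at most $e^{-c\ln^3L}$, and {\it moderate} if it is at most $e^{C\ln^2L}$.
\item An event holds {\it typically} if it fails with probability at most $e^{-c\ln^2L}$. Any $L^C$ such events typically hold together.
\end{itemize}
Scales that occur in one argument are powers of one another, so $L$ may be any of them. We first choose a small exponent $\alpha$. We then choose $\delta$ so small that the factors hidden in $\lesssim$ are negligible beside the powers of $L$ that occur. Finally we take $a$ large. All constants are uniform in $E\in I$.

We use the matrix Freedman inequality \cite{tropp} in this form. Suppose that a martingale of matrices of size $L^C$ has increments of norm at most $J$, and that its conditional variances sum to at most $V$ in norm. Then its change is typically at most $(\sqrt V+J)\ln^2L$ at all times.

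\subsection{Terminals}

For $T\subset T_0$, let $G^T$ be the Green function with $v_x$ replaced by $-iw$ on $T$. We call the sites of $T$ {\it terminals}. To {\it close} a terminal is to restore its $v_x$. The Lorentzian average of a Green function is obtained by opening a terminal \cite{lloyd}.

We call a random $T$ a {\it stopping set} if it is unaffected by changes of $v$ on $T$. Given such a $T$ and all other variables, the $v_x$ on $T$ are still independent and Lorentzian. Write $\Av_T$ for the average over them. Subharmonicity in each variable and the standard fractional moment bound \cite{am,aw} give
\begin{equation}
\ln\|G^T(x,y)\|\le\Av_T\ln\|G(x,y)\|,\qquad
\Av\|G^T(x,y)\|^{1/2}\le CW^{-1/2}.
\label{sub}
\end{equation}
If $\psi=G^T\varphi$, then $w\|1_T\psi\|^2\le\|\varphi\|\|\psi\|$. Hence $\|G^T\|\le2\|G\|+\|G\|^2\max|v_x+iw|^2/w$. On a torus of at most $L^C$ sites, Wegner's estimate \cite{wegner} therefore shows that typically
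\begin{equation}
\|G^T\|\le e^{\ln^2L}\quad\text{for all }T\subset T_0 .
\label{weg}
\end{equation}
If two systems agree on the support of an indicator function $\chi$ and on the adjacent sites, their Green functions obey
\begin{equation}
\chi G-G'\chi=G'[H_0,\chi]G .
\label{cmp}
\end{equation}

In a finite system the matrix $S=1+2iwG^T$, restricted to $T$, is unitary. Time reversal gives $S_{yx}=\sigma_2S_{xy}^{\rm t}\sigma_2$, so $S_{xx}=s_x$ is a scalar. Define
\[
c_{xy}=\tfrac12\|S_{xy}\|_\HS^2\ \ (x\ne y),\qquad c_{xx}=0,\qquad
c_x=\sum_yc_{xy}=1-|s_x|^2 .
\]
We regard the symmetric matrix $c$ as a network of conductances. For a real voltage $f$ and a {\it neutral} charge $q$, meaning $\sum q_x=0$, the energy and the resistance are
\[
\cE(f)=\tfrac12\sum_{x,y}c_{xy}(f_x-f_y)^2,\qquad
\cR(q)=\sup_f\langle q,f\rangle^2/\cE(f).
\]
Closing a terminal $u$ gives
\begin{equation}
S'_{xy}=S_{xy}+\zeta S_{xu}S_{uy},\qquad
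\zeta=\frac{\xi}{1-\xi s_u},\qquad \xi=\frac{v_u+iw}{v_u-iw}.
\label{close}
\end{equation}
The phase $\xi$ is uniform on the unit circle. Thus $\Av\zeta=0$, $\Av|\zeta|^2=1/c_u$ and $|\zeta|\le2/c_u$.

\medskip\noindent{\bf Lemma 1.} {\it Extend $f$ to $u$ by $f_u=\sum_xc_{ux}f_x/c_u$, and put $V_u(f)=\sum_xc_{ux}(f_x-f_u)^2$. Then
\[
\cE'(f)\ge\cE(f)+X_u(f),
\]
where the quadratic form $X_u$ has mean zero and $|X_u(f)|\le16V_u(f)/c_u$.}

\medskip\noindent{\it Proof.} Subtract a constant so that $f_u=0$. All sums omit $u$. Write $S_{xu}^\dagger S_{xu}=c_{xu}+{\bf b}_x\cdot\sigma$. Then $|{\bf b}_x|\le c_{xu}$, and $\sum{\bf b}_x=0$ by unitarity. Time reversal gives $S_{uy}S_{uy}^\dagger=c_{yu}-{\bf b}_y\cdot\sigma$. So $\frac12\|S_{xu}S_{uy}\|_\HS^2=c_{xu}c_{yu}-{\bf b}_x\cdot{\bf b}_y$, and
\begin{equation}
\Av\cE'(f)=\cE(f)+\frac1{c_u}\Bigl|\sum_x{\bf b}_xf_x\Bigr|^2 .
\label{gain}
\end{equation}
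Put $X_u=\cE'-\Av\cE'$. Its part linear in $\zeta$ is
\[
\tfrac12{\rm Re}\,\zeta\sum_{x,y}{\rm tr}(S_{xy}^\dagger S_{xu}S_{uy})(f_x^2-2f_xf_y+f_y^2).
\]
By unitarity $\sum_yS_{uy}S_{xy}^\dagger=-s_uS_{xu}^\dagger$, so the sum with $f_x^2$ is at most $2V_u$ in modulus. The same holds for $f_y^2$. The sum with $2f_xf_y$ is at most $4V_u$ because $\|S\|=1$. This part is therefore at most $8V_u/c_u$. The other part is $(|\zeta|^2-1/c_u)(c_uV_u+|\sum{\bf b}_xf_x|^2)$, which is also at most $8V_u/c_u$ in modulus. \hfill$\square$
\medskip

The last term of eq.~(\ref{gain}) is absent without spin. Its sign is fixed by time reversal, and it favors the metal.

\section{Stability of the metal under scaling}

\subsection{Closing many terminals}

We use scales $L_{k+1}=L_k^K$, with an absolute constant $K$ given below. We work on a torus whose sides are at least $L_k$ and at most a power of $L_k$.

A {\it weight} is a function $\omega$ with $e^{-2\ln^3L}\le\omega\le1$ that varies by at most a factor $2$ over a distance $L_k$. Replacing $c_{xy}$ by $\min(\omega_x,\omega_y)c_{xy}$ defines $\cE_\omega$ and $\cR_\omega$.

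A {\it sweep} consists of at most $\ln^3L$ rounds. In each round a set of terminals is chosen, using only the information revealed so far, and is closed in uniformly random order. Time $t$ counts the closures. Let $1/h_t$ be the number of terminals left in the current round, so that $\sum h_t\lesssim1$. We write $c(t)$ for the matrix $c$ at time $t$, extended by zero.

We shall use the following observation. Suppose that $c_x\ge w^2/2$, $|T|\ge1/\phi$, $\rho\le 1$, and
\begin{equation}
\cR(q)\le(1+\rho)\sum q_x^2/c_x+\phi\|q\|_1^2\quad\text{for neutral }q .
\label{H}
\end{equation}
For $f\ge0$, insert $q_x=c_xf_x-|T|^{-1}\sum_yc_yf_y$ in $\cE(f)\ge2\langle q,f\rangle-\cR(q)$. Since $\cE(f)=\sum c_xf_x^2-\langle f,cf\rangle$, this gives $\langle f,cf\rangle\lesssim\rho\|f\|_2^2+\phi\|f\|_1^2$. Applying it to $f+g$, we find
\begin{equation}
\langle f,cg\rangle\lesssim\rho(\|f\|_2^2+\|g\|_2^2)+\phi
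\qquad(f,g\ge0,\ \ \|f\|_1,\|g\|_1\le1).
\label{P}
\end{equation}

\medskip\noindent{\bf Lemma 2.} {\it Let $1/L\le\phi\le\rho\le L_k^{-\alpha/10}$. Assume that initially $c_x\ge w^2$, $c_{xy}\le\phi$ and eq.~(\ref{H}) holds, and that at least $1/\phi$ terminals survive the sweep. Then typically the following hold at all times, on the surviving terminals.

(a) $|c_x(t)-c_x(0)|\le\rho^{1/3}$, $c_{xy}(t)\lesssim\phi$, and $\cR(t)\le(1+\rho^{1/3})\cR(0)$.

(b) For $t_0\le t$,
\begin{equation}
c_{xy}(t)\lesssim c_{xy}(t_0)+\sum_{t_0\le s<t}h_s[c(s)^2]_{xy}
+\max_{t_0\le s<t,\,u}c_{xu}(s)c_{uy}(s)+\text{tiny}.
\label{ent}
\end{equation}

(c) Let $\omega$ be a weight. Suppose that each terminal $u$ that may be closed lies in a prescribed set $N_u$ such that
\begin{itemize}
\item $|\omega_x/\omega_u-1|\le\eta$ on $N_u$, where $\eta\max_x\#\{u:x\in N_u\}\le\phi$;
\item initially $\omega_u\cR_\omega(q)\lesssim\|q\|_2^2+\phi\|q\|_1^2$ for neutral $q$ on $N_u$.
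\end{itemize}
Then $\cR_\omega(t)\le2\cR_\omega(0)$ as long as $c_{xu}\le e^{-\ln^4L}$ for all these $u$ and all $x\notin N_u$.}

\medskip\noindent{\it Proof.} Put $\bar\phi=\phi\rho^{-1/10}$. Stop when one of the bounds $c_x\ge w^2/2$, $c_{xy}\le\bar\phi$, $\cR\le2\cR(0)$ first fails. For (c), stop also when $\cR_\omega\le2\cR_\omega(0)$ or the bound on $c_{xu}$ fails. We prove stronger bounds up to and including the stopping time.

{\it Entries.} By eq.~(\ref{close}), $S_{xy}$ is a martingale while $x$ and $y$ are open. Its squared increments are $\lesssim c_{xu}c_{uy}$, and its conditional variances are $\lesssim h_s[c(s)^2]_{xy}$. Freedman's inequality, with a union bound over dyadic values of the right side of eq.~(\ref{ent}), gives (b). For $x=y$ it gives $|s_x(t)-s_x(0)|\lesssim\bar\phi^{1/2}$.

{\it Resistances.} We treat a weight as in (c). The case $\omega=1$ is included, with $N_u$ the whole torus and $\eta=0$. Equation~(\ref{H}) implies $({\rm osc}f)^2\le e^{3\ln^3L}\cE_\omega(f)$, where osc is the maximum minus the minimum. So all terms containing $S_{xu}$ or $S_{ux}$ with $x\notin N_u$ are tiny multiples of $\cE_\omega$.

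On $N_u$ take $q_x=c_{ux}(f_x-\bar f)$, with $\bar f$ chosen to make $q$ neutral. Put $V=\langle q,f\rangle$. Then $\|q\|_2^2\le\bar\phi V$, $\|q\|_1^2\le V$ and $V^2\le\cR_\omega(q)\cE_\omega(f)$. This gives the first of the bounds
\begin{equation}
\omega_uV_u\lesssim\bar\phi\,\cE_\omega,\qquad
\sum_u\omega_uV_u\le C\cE_\omega .
\label{V}
\end{equation}
The second holds because $V_u(f)\le\sum_xc_{ux}(f_x-f_u)^2$ for any value of $f_u$.

Now replace $\omega$ by $\omega_u$ on $N_u$ and apply Lemma 1. We obtain
\[
\cE_\omega'(f)\ge\min_{f_u}(\cE_\omega+X-D_u)(f),\qquad X=(1-\eta)\omega_uX_u .
\]
Here $D_u$ is $2\eta$ times the part of $\cE_\omega$ inside $N_u$, plus a tiny multiple of $\cE_\omega$. Thus $\sum_uD_u\lesssim\phi\,\cE_\omega$.

Regard the forms as matrices, and write $R=\cR_\omega=\cE_\omega^{-1}$. Minimization over $f_u$ restricts the inverse matrix to charges that vanish at $u$. Since $(1+y)^{-1}\le1-y+2y^2$ for $|y|\le\frac12$, on such charges
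\begin{equation}
R'\le R-RXR+R(3D_u+4XRX)R .
\label{R}
\end{equation}
Lemma 1 and eq.~(\ref{V}) give $XRX\lesssim\bar\phi\,\omega_uV_u$.

Use $\cR_\omega(0)$ as the inner product on the initial neutral charges. View each form on the current charges as an operator that vanishes on their orthogonal complement. The term $RXR$ has mean zero, norm $\lesssim\bar\phi$ and conditional variance $\lesssim h_t\bar\phi$, by eq.~(\ref{V}) and $R\le2\cR_\omega(0)$. The last term of eq.~(\ref{R}) is positive, with norm $\lesssim\bar\phi$ and conditional mean $\lesssim h_t\bar\phi$. By Freedman's inequality their sums over time are $\lesssim\bar\phi^{1/2}\le\rho^{9/20}$. This proves the claims about $\cR$ and $\cR_\omega$.

{\it The bound on $c_{xy}$.} Equation~(\ref{ent}) gives $c(t)\lesssim\phi+\sum h_sc(s)^2$ entry by entry. Insert this bound in the first factor of $c(s)^2$. Row and column sums are at most one, so
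\[
c(t)\lesssim\phi+\sum_{s'<s<t}h_sh_{s'}\,c(s')^2c(s).
\]
Rows of $c$ have squared norm at most $\bar\phi$. By what we have just shown, eq.~(\ref{P}) applies to the middle factor with $\rho^{9/20}$ in place of $\rho$. Hence $c_{xy}(t)\lesssim\phi+\rho^{9/20}\bar\phi\lesssim\phi$, which is much smaller than $\bar\phi$. \hfill$\square$

\subsection{A finite size criterion}

Consider a cubic torus of side $L=L_k$, with a set of terminals and real potentials elsewhere. We call it {\it regular} if the following hold.
\begin{itemize}
\item[(R1)] $\|G^T\|\le e^{\ln^2L}$, and $\|G^T(x,y)\|\le e^{-\ln^3L}$ for $|x-y|\ge L/100$.
\item[(R2)] $c_x\ge(1+2^{-k})w^2$, $c_{xy}\le L^{-\alpha}$, and every $Q(z,L/100)$ contains a terminal.
\item[(R3)] For all $z$, all $f$ and all neutral $q$ on $Q(z,L/10)$,
\[
\langle q,f\rangle^2\le(w^{-3}\|q\|_2^2+L^{-\alpha}\|q\|_1^2)\,e(z).
\]
Here $e(z)$ is the energy of the edges inside $Q(z,L/5)$, plus $e^{-\ln^3L}$ times the squared oscillation of $f$ on that cube.
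\end{itemize}

We define terminal sets $T_0\supset T_1\supset\cdots$ recursively. A site $z$ is {\it $k$-good} if, in $Q(z,L_k/3)$, the set $T_k$ and the potentials off $T_k$ coincide with those of some regular torus of side $L_k$. Otherwise it is {\it $k$-bad}. Put
\[
b_1=L_k^{130},\quad \ell_1=b_1^{30},\quad b_2=\ell_1^2,\quad
\ell_2=b_2^{30},\quad \ell=\ell_2^3,\quad L_{k+1}=\ell^6 .
\]
This fixes $K$. With two new independent families of labels, let $T_{k+1}$ be $T_k\cap\cS(b_1)\cap\cS(b_2)$, less all sites within $\ell_2^2$ of a $k$-bad site.

By induction, $T_k$ is a stopping set, and goodness does not depend on $v$ on $T_k$. Membership in $T_k$ depends only on variables within $L_k/100$, and goodness only on variables within $0.4L_k$. Let $P_k$ be the probability that the torus of side $L_k$, with terminals $T_k$, is not regular. In any larger system a given site is then $k$-bad with probability at most $P_k$.

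\medskip\noindent{\bf Proposition 1.} {\it Let $\alpha\le5/K$ and let $L_0\ge100a$. If $P_0\le L_0^{-8K}$, then $P_k\le L_k^{-8K(3/2)^k}$ for every $k$.}
\medskip

The proof needs two more lemmas. We first note a consequence of (R1). Suppose that $z$ is $k$-good and that the terminals of $T_k$ in $Q(z,L_k/3)$ are open. Let $\psi$ solve the Schr\"odinger equation in this cube, at an energy that differs from $E$ by a tiny amount. Applying the Green function of the regular torus to the equation for $1_{Q(z,L_k/4)}\psi$ gives
\begin{equation}
|\psi(z)|\le\text{tiny}\times\max_{Q(z,L_k/3)}|\psi| .
\label{loc}
\end{equation}

\medskip\noindent{\bf Lemma 3.} {\it Suppose that all sites of a torus are $k$-good, that $T=T_k$, and that eq.~(\ref{weg}) holds. Then (R2) holds up to tiny errors. Let $\rho_k=L_k^{-\alpha/3}$. Let $\Omega$ be a cube of side at least $L_k$, and let a weight $\omega$ be at least $\omega_*$ within $L_k$ of $\Omega$. For neutral $q$ on $\Omega$,
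\begin{equation}
\omega_*\cR_\omega(q)\le(1+\rho_k)\sum_x\frac{q_x^2}{c_x}
+\rho_k\sum_{x,y}\Gamma_{xy}|q_x||q_y|,\qquad
\Gamma_{xy}=\frac{L_k}{L_k+|x-y|}.
\label{glue}
\end{equation}
The same holds with $\Gamma=1$ for a box $L\times L\times M$ with $L\le M\le L^2/L_k$.}

\medskip\noindent{\it Proof.} Use eq.~(\ref{cmp}) with $\chi=1_{Q(z,L_k/4)}$. The rows of $S$ in $Q(z,L_k/5)$ agree with those of a regular torus up to tiny errors. So (R2) and (R3) hold near each $z$, up to tiny errors and with another tiny coefficient in $e(z)$.

Let $z$ run over a grid of spacing about $L_k/50$. By (R3) with $q=\delta_x-\delta_y$, the squared oscillation in $e(z)$ is $\lesssim\sum_{|z'-z|\le L_k}e(z')$. It can therefore be absorbed, and $\sum_z\omega_ze(z)\le C\cE_\omega(f)$.

Let $\bar f_x$ be the mean of $f$ over $Q(x,L_k/100)$ with weights proportional to $c_{xy}$. Put $F_z=\bar f_{x(z)}$, where $x(z)$ is a terminal within $L_k/100$ of $z$. By (R2) and (R3),
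\[
|\bar f_x-F_z|^2+|F_{z'}-F_z|^2\lesssim L_k^{-\alpha}e(z),
\]
when $z=z(x)$ is the grid point nearest to $x$ and $z'$ is a neighbor of $z$. Write
\[
\langle q,f\rangle=\sum q_x(f_x-\bar f_x)+\sum q_x(\bar f_x-F_{z(x)})+\sum q_xF_{z(x)} .
\]
Abbreviate $\Gamma(q)=\sum\Gamma_{xy}|q_x||q_y|$. The first sum is the energy pairing of $q/c$ with $f$ in the network of edges of length at most $L_k/100$. In that network $c_x$ is changed by a tiny amount, and the energy of $q/c$ exceeds $\sum q_x^2/c_x$ by $\lesssim L_k^{-\alpha}\Gamma(q)$.

The squares of the other two sums are $\lesssim L_k^{-\alpha}\Gamma(q)\cE_\omega(f)/\omega_*$. For the second sum this is the Cauchy--Schwarz inequality. For the third, we use that the Neumann Green function of an $n\times n\times m$ box in ${\mathbb Z}^3$, $m\ge n$, is at most $C/(1+|z-z'|)+Cm/n^2$ in modulus. Finally use $(A+B)^2\le(1+\rho_k)A^2+(1+1/\rho_k)B^2$. \hfill$\square$

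\medskip\noindent{\bf Lemma 4.} {\it Suppose that all sites of the torus of side $L=L_{k+1}$ are $k$-good. Let $(\cS,b)$ be $(\cS(b_1),b_1)$ or $(\cS(b_1)\cap\cS(b_2),b_2)$. Let $T_k\cap\cS\subset T\subset T_k$, with $T$ independent of $v$ on $T_k$. Then typically $\|G^T(x,y)\|\le e^{-\ln^5L}$ for $|x-y|\ge b^{30}$.}

\medskip\noindent{\it Proof.} By eq.~(\ref{weg}) it suffices to work at energy $E+i\eta_0$, with $\eta_0=e^{-2\ln^5L}$. All Green functions then have norm at most $1/\eta_0$. As a function of the $v_u$, $u\in T_k$, the matrix $G(x,y)$ has the orthogonal decomposition \cite{es}
\[
G(x,y)=\sum_{U\subset T_k}F_U,\qquad
F_U=\sum_{U'\subset U}(-1)^{|U\setminus U'|}G^{T_k\setminus U'}(x,y).
\]
The matrix $G^T(x,y)$ is the sum of the terms with $U\cap T=\emptyset$.

A set with $|U|>b^{12}$ contains $cb^9$ sites at mutual distances greater than $2b$. These belong to $\cS$ independently, each with probability at least $b^{-8}/4$. So such sets contribute at most $C\eta_0^{-2}e^{-cb}$ to the mean square of $G^T(x,y)$.

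If $|U'|\le b^{12}$, a cubic shell of thickness $b^{17}$ separates $x$ from $y$ and avoids $U'$. Iterating eq.~(\ref{loc}) bounds $G^{T_k\setminus U'}(\cdot,y)$ by $2^{-b^{16}}/\eta_0$ in the middle of the shell. Equation~(\ref{cmp}) with $G'=G$ transfers this bound to $x$, at the cost of a factor $L^C/\eta_0$. There are only $e^{Cb^{12}\ln L}$ such terms. Markov's inequality completes the proof. \hfill$\square$

\subsection{Proof of Proposition 1}

We work on the torus of side $L=L_{k+1}$ and put $J=4K$. We shall show that
\begin{equation}
P_{k+1}\le(L^4P_k)^J+e^{-c\ln^2L}.
\label{rec}
\end{equation}
If $P_k\le L_k^{-n}$ with $n\ge8K$, the first term is at most $L^{-2n}$. Since $\ln L_k=K^k\ln L_0$, the proposition follows.

{\it Step 1. An auxiliary sample without bad sites.} Take a $k$-bad site $z_1$, if there is one. For $j=1,\dots,J$, make a separate trial in which all variables in $Q(z_1,3jL_k)$ that enter level $k$ are replaced by independent copies. The trial succeeds if all sites within $L_k/2$ of this cube are now good. Other sites are unaffected.

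The $J$ trials use the old variables only in disjoint shells. They are therefore independent, and each fails with probability at most $CL_k^3P_k$. Keep the first successful trial, and repeat with a remaining bad site $z_2$, and so on.

The centers $z_i$ are bad in the true sample and are more than $L_k$ apart. So $J$ centers are needed with probability at most $(L^3P_k)^J$. For any prescribed list of centers and radii, the modified sample has the original distribution. A union bound over these lists shows that the procedure ends successfully, with fewer than $J$ centers, except with probability $(L^4P_k)^J$.

Let $D=\bigcup Q(z_i,4JL_k)$. All samples examined have the same potentials and the same $T_k$ outside $D$. No decision depended on $v$ on $T_k\setminus D$. We give the auxiliary terminals inside $D$ new values of $v$. Then, given all decisions, the $v_x$ on the auxiliary terminals are independent and Lorentzian. By the same union bound, eq.~(\ref{weg}) typically holds for the auxiliary sample.

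{\it Step 2. A sweep of the auxiliary sample.} In round one, close the terminals outside $\cS(b_1)$. In round two, close those outside $\cS(b_2)$. In round three, close those in $D$. Further rounds, confined to the cubes $Q(z_i,\ell_2^2)$, are specified in Step 4. By (R2) and the independence of the labels, typically every cube of radius $b_2^5$ retains a terminal after round two. Lemma 3 allows us to apply Lemma 2 with $\phi=\rho=\rho_k$.

Lemma 4 gives decay beyond $\ell_1$ during round one, and beyond $\ell_2$ during round two. Call the system after round two the {\it reference system}. Any system that obeys eq.~(\ref{weg}), and differs from the reference system only in the cubes $Q(z_i,2\ell_2^2)$, satisfies
\begin{equation}
\|G^T(x,y)\|\le e^{-\ln^4L}\qquad(|x-y|\ge\ell).
\label{range}
\end{equation}
To see this, choose a cube about $x$, of radius between $\ell/4$ and $\ell/2$, whose boundary stays $3\ell_2$ away from those cubes. Comparison with the reference system by eq.~(\ref{cmp}) bounds $G^T(u,y)$ for $u$ at this boundary. Equation~(\ref{cmp}) with $G'=G$ then bounds $G^T(x,y)$. Only moderate factors are lost.

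For each site $z$, use the weight
\begin{equation}
\omega_x=\max\bigl\{e^{-{\rm dist}(x,Q(z,L/8))/\ell^5},\ e^{-2\ln^3L}\bigr\}
\label{om}
\end{equation}
and the sets $N_u=Q(u,\ell)$. Then $\eta\le2\ell^{-4}$, and Lemma 2(c) applies by eqs.~(\ref{glue}) and (\ref{range}).

{\it Step 3. The conductances become smaller.} Let $t_0$ be the end of round one, and put $\phi_1=L_k/b_1=L_k^{-129}$. From then on the terminals are more than $b_1$ apart, so
\begin{equation}
\Gamma(q)\le\|q\|_2^2+\phi_1\|q\|_1^2 .
\label{sep}
\end{equation}
By eq.~(\ref{glue}) and Lemma 2(a), eq.~(\ref{H}) holds for $s\ge t_0$ with $\rho=L_k^{-\alpha/10}$ and $\phi=\phi_1$. Taking $g=c(s)f$ in eq.~(\ref{P}) gives
\[
\|c(s)f\|_2^2\lesssim L_k^{-\alpha/10}\|f\|_2^2+\phi_1\qquad(f\ge0,\ \|f\|_1\le1).
\]
Hence, for some $m$ depending only on $\alpha$, every product of $m$ such matrices has entries $\lesssim\phi_1^{1/2}$.

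Let $\mu(r)$ be the maximum of $c_{xy}(s)$ over $s\ge t_0$ and $|x-y|>r$. Take $r\ge\ell_1$, and call an entry long if $|x-y|>2r$. Long entries of $c(t_0)$ are tiny. By eq.~(\ref{ent}), the long part of $c(t)$ is therefore
\[
\lesssim\sum_{s\ge t_0}h_sc(s)^2+\rho_k\mu(r)+\text{tiny}.
\]
Consider an entry at distance greater than $2mr$ of a product of fewer than $m$ matrices. Each of its terms has a long factor. Inserting the last bound gives a weighted sum of products with one more factor, with total weight $\lesssim1$. The remainder is $\lesssim\rho_k\mu(r)+\text{tiny}$. After $m-1$ insertions,
\[
\mu(2mr)\lesssim\phi_1^{1/2}+\rho_k\mu(r).
\]
A bounded number of iterations gives $\mu(b_2)\lesssim\phi_1^{1/2}$. So from the end of round two onward, all auxiliary conductances are at most $L_k^{-60}$.

{\it Step 4. Return to the true sample.} After round three the terminals lie outside $D$, so they are also terminals of the true sample. Let $S$ and $\tilde S$ be the true and auxiliary matrices for the current terminals. Then $U=S-\tilde S$ has norm at most $2$ and rank at most $r=2|D|\le CL_k^3$. The squared row norms $u_x=\sum_y\|U_{xy}\|_\HS^2$ sum to at most $4r$.

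In a further round, close $A=\{x:u_x>L_k^{-20}\}$ in both samples, with the true values of $v$. We claim that, with conditional probability at least $1/2$, the new rows obey
\begin{equation}
\max_xu_x\lesssim L_k^{-7}.
\label{rows}
\end{equation}

Since $|A|\le CL_k^{23}$, Step 3 gives $1-\|\tilde S_{AA}\|\gtrsim1$. So closing $A$ changes each remaining row of $\tilde S$ by a vector of squared norm $\lesssim|A|L_k^{-60}$.

For $S$, let $B=S_{T\setminus A,A}$ and let $Z$ be the diagonal matrix of the phases $\xi$ on $A$. The change is
\[
Y=BZ(1-S_{AA}Z)^{-1}S_{A,T\setminus A}.
\]
It has mean zero. Unitarity before and after the round gives $\|Y\|\le2$ and $\Av YY^\dagger=BB^\dagger$.

Split the range of $B$ by projections $\Pi_>$ and $\Pi_<$, according to whether the squared singular value exceeds $L_k^{-10}$. The rows of $B$ have squared norm $\lesssim L_k^{-20}$. Since $\Pi_>\le L_k^{10}BB^\dagger$, the rows of $\Pi_>Y$ have squared norm $\lesssim L_k^{-10}$.

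On the kernel of $U_{AA}$, which has codimension at most $r$, the form $B^\dagger B=1-S_{AA}^\dagger S_{AA}$ is $\gtrsim1$. Thus $\Pi_<$ has rank at most $r$, and
\[
\Av\|\Pi_<Y\|_\HS^2=\|\Pi_<B\|_\HS^2\le rL_k^{-10}.
\]
Markov's inequality proves the claim.

Repeat until eq.~(\ref{rows}) holds. Typically this takes at most $\ln^2L$ rounds. By eq.~(\ref{cmp}), $u_x$ is tiny when $x$ is farther than $2\ell_2$ from $D$ and from the earlier sets $A$. So all these rounds stay in the cubes $Q(z_i,\ell_2^2)$, as required in Step 2.

The true sample now has $c_{xy}\le L_k^{-6}$ and $|c_x-\tilde c_x|\le L_k^{-3}$. To compare energies, note that by eq.~(\ref{range}) it suffices to keep the entries of $U$ inside the cubes $Q_i=Q(z_i,2\ell)$. Time reversal makes row and column norms equal. Therefore
\[
\sum_{x,y\in Q_i}\|U_{xy}\|_\HS^2(f_x-f_y)^2
\le4\min_{\bar f}\sum_{x\in Q_i}u_x(f_x-\bar f)^2
\lesssim\frac{L_k^{-7}+r\phi_1}{\omega_{z_i}}\,\tilde\cE_\omega(f).
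\]
The last step repeats the proof of eq.~(\ref{V}) with $q_x=u_x(f_x-\bar f)$. By the triangle inequality, $\cR_\omega\le(1+L_k^{-3})\tilde\cR_\omega$, both for $\omega=1$ and for the weights (\ref{om}).

{\it Step 5. Regularity.} In the true sample, close the remaining terminals within $\ell_2^2$ of a bad site. This leaves exactly $T_{k+1}$. All bad sites lie in $D$, so eq.~(\ref{range}) remains valid. Lemma 2 applies with $\phi=L_k^{-6}$ and $\rho=L_k^{-\alpha/10}$.

Equations (\ref{weg}) and (\ref{range}) give (R1). The total change of $c_x$ is at most $2L_k^{-\alpha/30}\le2^{-k-1}w^2$. Also $c_{xy}\lesssim L_k^{-6}$, which is below $L^{-\alpha}$. With the density of terminals found in Step 2, this gives (R2).

Altogether $\cR_\omega$ has increased by at most a factor $5$. Equations (\ref{glue}) and (\ref{sep}) thus give $\cR_\omega(q)\le w^{-3}\|q\|_2^2+L^{-\alpha}\|q\|_1^2$ on $Q(z,L/10)$. Extend $f$ outside $Q(z,L/5)$ by one of its values inside. Then $\cE_\omega(f)\le e(z)$, which gives (R3). This proves eq.~(\ref{rec}). \hfill$\square$

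\section{The initial length scale}

\noindent{\bf Proposition 2.} {\it There is $\alpha>0$, independent of $\delta$ for small $\delta$, such that the torus of side $L_0=\lceil a^4w^{-1}\ln^{20}a\rceil$, with terminals $T_0$, is typically regular.}
\medskip

In particular $P_0\le L_0^{-8K}$ for large $a$. We may decrease $\alpha$ so that Proposition 1 applies. In this section $\lesssim$ hides only powers of $\ln a$.

Let $g=(H_0-E-i0)^{-1}(0,0)$, a scalar with ${\rm Im}\,g>0$. Put
\[
\tau=\frac{-iw}{1-iwg},\qquad
\bar G=(H_0+a^{-4}\tau-E)^{-1},\qquad
\gamma=-a^{-4}{\rm Im}\,\tau=pw(1+O(w)).
\]
By the Combes--Thomas bound \cite{aw}, a Green function of norm $O(1/\gamma)$ decays at a rate $c\gamma$. So $\bar G$ on the torus differs from its infinite volume value by a tiny amount.

\subsection{The clean Green function}

The Fermi surface is compact and analytic, and ${\bf s}\ne0$ on it. It has no planar piece. Indeed, every plane contains a line ${\bf k}+t{\bf n}$ for which one $|n_j|$ exceeds the other two. On this line the coefficient of $e^{2in_jt}$ in $\det(H_0-E)$ has modulus $\cos^2\theta+\sin^2\theta=1$.

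An analytic surface without planar pieces is of finite type. Fourier transforms of smooth densities on it decay as a power of $|x|$, uniformly for nearby energies (Ref.~\citen{stein}, Chap.~VIII, \S3.2). Their energy derivatives are $O(1+|x|)$, so integration over the energy costs only a logarithm. Hence, for some $0<\alpha_0<1/2$,
\begin{equation}
\|\bar G(x)\|\le C(1+|x|)^{-\alpha_0},\qquad
|\bar G(0)-g|\lesssim\gamma,\qquad
\int\|\bar G({\bf k})\|\,{\rm d}{\bf k}\lesssim1 .
\label{free}
\end{equation}

Let $\kappa(x)$ be the even probability distribution proportional to $\|\bar G(x)\|_\HS^2$. We claim that
\begin{equation}
|\hat\kappa({\bf q})|\le1-c\min(1,|{\bf q}|^2/\gamma^2).
\label{gap}
\end{equation}
By Parseval's identity, $1\mp\hat\kappa({\bf q})$ is comparable to $\gamma\int\|\bar G({\bf k}+{\bf q})\mp\bar G({\bf k})\|^2{\rm d}{\bf k}$. Let $e({\bf k})$ be the band energy measured from $E-a^{-4}{\rm Re}\,\tau$. We integrate only over the shell $|e|\le\gamma$. There $\bar G({\bf k})=\Pi({\bf k})/(e-i\gamma)+O(1)$, where $\Pi$ is an eigenprojection of ${\bf s}({\bf k})\cdot\sigma$. There are three cases.

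First let ${\bf q}$ be small, and put $d=e({\bf k}+{\bf q})-e({\bf k})$. Up to $O(1)$, the traces of the two Green functions are $1/(e+d-i\gamma)$ and $1/(e-i\gamma)$. The $O(1)$ terms differ by $O(|{\bf q}|)$. By cubic symmetry, $|d|\ge c|{\bf q}|$ on a fixed fraction of the shell. There the difference of the traces is at least $c\gamma^{-1}\min(1,|{\bf q}|/\gamma)$, and their sum is at least $c/\gamma$, in modulus.

Next let ${\bf q}=(\pi,\pi,\pi)+{\bf q}'$ with ${\bf q}'$ small, so that $H_0({\bf k}+{\bf q})=-H_0({\bf k}+{\bf q}')$. Then
\[
{\rm tr}\,\Pi({\bf k})\bar G({\bf k}+{\bf q})=\frac1{-e-d-i\gamma}+O(1+|{\bf q}'|^2/\gamma),
\]
where the real number $d$ varies by $O(\gamma|{\bf q}'|)$ along a normal segment across the shell. The phase of this fraction and that of $1/(e-i\gamma)$ rotate in opposite directions. For either relative sign, their mean square distance on the segment is therefore at least $c/\gamma^2$. The constant is uniform by compactness in $d/\gamma\in[-\infty,\infty]$.

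In the remaining case take the commutator with ${\bf s}({\bf k}+{\bf q})\cdot\sigma$, which commutes with $\bar G({\bf k}+{\bf q})$. It suffices that ${\bf s}({\bf k})\times{\bf s}({\bf k}+{\bf q})$ does not vanish on the whole Fermi surface. If it did, $\cos q_n+\sin q_n\cot k_n$ would be independent of $n$ on an open piece. If some $\sin q_n\ne0$, this confines ${\bf k}$ to a plane or a curve. Otherwise ${\bf q}$ is $0$ or $(\pi,\pi,\pi)$. This proves eq.~(\ref{gap}).

\subsection{Conditions (R1) and (R2)}

Let $A\ge0$ be translation invariant. Let $X$ be a stationary random set of density $p_X$, determined by labels within distance $a$, with at most $N$ sites in any cube of side $a$. Divide the torus into cells of side comparable to $a$, and these into boundedly many independent families. Freedman's inequality gives, typically,
\begin{equation}
\|A^{1/2}(1_X-p_X)A^{1/2}\|\lesssim NA_0+(NA_0p_X\|A\|)^{1/2},\qquad A_0={\rm tr}A(0,0).
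\label{bern}
\end{equation}

We omit the $\epsilon_x$ at first. For $0\le t\le a^{-4}$, let $T(t)$ be the set of impurities with label at most $t$. Let $G_t$ be the Green function for the potential $-iw1_{T(t)}+(a^{-4}-t)\tau$. It interpolates between $\bar G$ and $G^{T_0}$. The mean potential differs from $a^{-4}\tau$ by $O(\gamma w)$. Apply eq.~(\ref{bern}) with $A=|\bar G|$ and $X=T(t)$, on a fine grid of times, and sum the Neumann series. For all $t$,
\begin{equation}
G_t=\bar G+|\bar G|^{1/2}Y_t|\bar G|^{1/2},\qquad\|Y_t\|\lesssim w^{1/2}.
\label{neu}
\end{equation}
In particular $\|G_t(x,y)\|\lesssim1$ and $\sum_u\|G_t(x,u)\|^2\lesssim1/\gamma$.

Call a site {\it blocked} at time $t$ if a label within distance $a$ is at most $t$. Equation~(\ref{bern}), with $N\le Ca^3$ and $p_X\le C/a$, shows that the last sum restricted to blocked sites is $\lesssim1/a\gamma$.

Consider pairs $x,y$ at distance greater than $a$, each of which is unblocked or an impurity. We track $G_t(x,y)$ for these pairs, and $G_t(x,x)-g$ for unblocked $x$. Stop when one of them exceeds $\Delta=a^{-\alpha_0/2}$.

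An unblocked site $u$ becomes an impurity at rate $1/(1-t)$. This changes $G_t(x,y)$ by $-\tau_uG_t(x,u)G_t(u,y)$, where $\tau_u=\tau+O(w^2\Delta)$. Between jumps, ${\rm d}G_t/{\rm d}t=\tau G_t^2$. The contributions to a tracked entry are as follows.
\begin{itemize}
\item For unblocked $u$ farther than $a$ from $x$ and $y$, the jumps and the continuous change cancel on average, up to a total $\lesssim w\Delta+a^{-4}$. The jumps are $\lesssim w\Delta^2$ and their total variance is $\lesssim w\Delta^2$.
\item All other $u$ contribute $\lesssim1/a$ to the continuous change.
\item A jump at $x$ or $y$ changes an off-diagonal entry by $\lesssim w\Delta$. Any other jump within distance $a$ ends the tracking of the entry.
\end{itemize}
By eq.~(\ref{free}) and Freedman's inequality, the tracked quantities are typically $\lesssim a^{-\alpha_0}+w^{1/2}\Delta\ll\Delta$. So the process is not stopped.

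Adding the $\epsilon_x$ changes $Y_t$ and the entries of $G_t$ by $\lesssim W/\gamma\le Ca^{\delta-1}$. Thus $\|G^{T_0}\|\le2/\gamma$, which gives (R1). Moreover $c_{xy}\le a^{-\alpha_0}$ and $|c_x/(4w\,{\rm Im}\,g)-1|\lesssim w^{1/2}$. Typically each cube of side $1/\gamma$ contains a number of impurities comparable to $n=p/\gamma^3$. This gives (R2) for $\alpha\le\alpha_0/5$.

\subsection{Condition (R3)}

Discard the edges longer than $\gamma^{-1}\ln^2a$, divide $c$ by $\max c_x$, and fill in the diagonal to obtain a symmetric stochastic matrix $P$. Write $\kappa$ also for convolution by $\kappa$.

Equations (\ref{bern}) and (\ref{neu}) give $w\sum_{y\in T_0}\|G^{T_0}(x,y)-\bar G(x,y)\|^2\lesssim w$. Hence the rows and columns of $P-p^{-1}1_{T_0}\kappa1_{T_0}$ have absolute sums $\lesssim w^{1/2}$.

By the last bound in eq.~(\ref{free}), $\int|\hat\kappa|\lesssim\gamma$. Equation~(\ref{bern}), with $A$ the absolute value of the operator $\kappa$, therefore gives $\|A^{1/2}(p^{-1}1_{T_0}-1)A^{1/2}\|\lesssim w^{1/2}$. It follows that
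\begin{equation}
\|P^j-p^{-1}1_{T_0}\kappa^j1_{T_0}\|\lesssim w^{1/2}\qquad(j\le\ln^{17}a).
\label{pow}
\end{equation}

For $j=2\lceil\ln^2a\rceil$, eq.~(\ref{gap}) gives $\kappa^j(x)\lesssim\gamma^3$. Thus $\|P^jf\|_2\lesssim w^{1/2}\|f\|_2+n^{-1/2}$ for probability vectors $f$. We iterate this $O(1/\delta)$ times. For some $m=O(\ln^2a)$, the rows of $P^m$ then have norm $\lesssim n^{-1/2}$.

Now take $j=2\lceil\ln^{16}a\rceil$. By eq.~(\ref{gap}), only wave vectors $|{\bf q}|\le\gamma/\ln^7a$ contribute appreciably to $\kappa^j$. For $|x|\le\gamma^{-1}\ln^6a$ their contributions are nonnegative, so $\kappa^j(x)\ge1/2L_0^3$. Evaluate eq.~(\ref{pow}) between two rows of $P^m$. The error is $\lesssim w^{1/2}/n$, so
\[
P^{2m+j}(x,y)\gtrsim1/n\qquad(|x-y|\le\gamma^{-1}\ln^5a).
\]
Paths of $2m+j$ steps have length $O(\gamma^{-1}\ln^{18}a)\ll L_0$. Apply the Cauchy--Schwarz inequality along these paths, and then along chains of adjacent cubes of side $1/\gamma$. We obtain
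\[
\min_{\bar f}\sum_{x\in T_0\cap Q(z,L_0/10)}(f_x-\bar f)^2\lesssim e(z)/w .
\]
This implies (R3) and proves Proposition 2. \hfill$\square$

\section{Existence of the Anderson transition}

{\it Proof of (i).} Let ${\cal B}_k$ be the event that the origin lies in all the sets $\cS(b_1)$ and $\cS(b_2)$ used to construct $T_k$. It is independent of $H$, and $\Pb({\cal B}_k)\ge1/L_k$. Let ${\cal A}_k\subset{\cal B}_k$ be the event that $0\in T_k$ and that $0$ is $k$-good. Badness at level $j$ is independent of later labels. So Propositions 1 and 2 give
\[
\Pb({\cal A}_k|{\cal B}_k)\ge p-\sum_jL_jL_{j+1}^3P_j\ge p/2 .
\]

When $0\in T_0$, put $s=1+2iwG^{\{0\}}(0,0)$, evaluated at $E+i0$ on the infinite lattice. For almost every $E$ this limit exists almost surely, and $|s|\le1$. At $E+i\eta$, averaging over $v$ on $T_k$ opens these terminals. On ${\cal A}_k$ compare the result with a regular torus, using eqs.~(\ref{cmp}) and (\ref{sub}), and let $\eta\to0$. By (R2),
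\begin{equation}
\limsup_{k\to\infty}\Av\bigl(|\Av_{T_k}s|\ \big|\ {\cal A}_k\bigr)\le1-w^2/2 .
\label{ac}
\end{equation}

Suppose that $|s|=1$ almost surely. Approximate $s$ in mean, within $\varepsilon$, by a function $s'$ of the impurities and potentials in a finite cube, not involving $v_0$. Given ${\cal A}_k$, the mean error is at most $2\varepsilon/p$. For large $k$ the cube contains no other site of $T_k$, so $\Av_{T_k}s'=s'$. The left side of eq.~(\ref{ac}) is then at least $1-4\varepsilon/p$. This is a contradiction for small $\varepsilon$.

Hence $|s|<1$ with positive probability. On this event the self-energy at the origin is finite and not real, so $0<{\rm Im}\,G(0,0)<\infty$. Each subinterval of $I$ therefore carries absolutely continuous spectrum with positive probability. By ergodicity it does so almost surely. \hfill$\square$

\medskip
{\it Proof of (iii).} This is the argument of Aizenman and Molchanov \cite{am}. For $y\ne x$, $G(x,y)$ is $G(x,x)$ times a sum of six terms. Each term is an SU(2) matrix times a Green function, from a neighbor of $x$ to $y$, of the lattice without $x$. Averaging over $\epsilon_x$ and iterating gives
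\[
\Av\|G(x,y)\|^{1/2}\le(CW^{-1/2})^{|x-y|+1},
\]
uniformly in the volume and in the complex energy. For large $W$, Jensen's inequality gives $\lambda\le1$. Also ${\rm Im}\,G(x,x)\le\eta\sum_y\|G(x,y)\|^2$ tends to zero in probability as $\eta\to0$. This excludes absolutely continuous spectrum. \hfill$\square$

\section{Lower bound on the $\beta$ function}

We now prove (ii). Constants may depend on $a$ and $W$.

\subsection{A triangle inequality}

In a long bar with no terminals, $G(x,y)$ is a real multiple of an SU(2) matrix. Norms of such matrices multiply. Put $d(x,y)=-\ln\|G(x,y)\|$. The following three variables have exponential upper tails, uniformly in the size of the bar.

The first is $-d(x,y)$, by eq.~(\ref{sub}).

The second is $d(x,z)-d(x,y)-d(y,z)$ for distinct sites. Let $t=1/G(y,y)$, which is $\epsilon_y$ plus a real constant. Then $G(x,y)=A/t$, $G(y,z)=B/t$ and $G(x,z)=F+AB/t$, with $A,B,F$ independent of $t$. If the variable exceeds $u$, then $|t||1+t\,\frac12{\rm tr}F(AB)^{-1}|\le e^{-u}$. This confines $t$ to a set of measure at most $8e^{-u}$.

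The third is $d(x,y)$ for neighboring sites. Take the Schur complement onto $x$, $y$ and their at most ten other neighbors. Its entries have tails decaying as a power, by eq.~(\ref{sub}). An entry of $G(x,y)$ is a cofactor divided by the determinant. The cofactor is a polynomial of bounded degree in the $\epsilon$ on these sites. Its coefficient of $\epsilon_x\epsilon_y\prod_{u\ne x,y}\epsilon_u^2$ is, up to sign, an entry of the hopping matrix. We choose an entry of modulus at least $1/\sqrt2$. Such a polynomial is smaller than $e^{-u}$ with probability at most $Ce^{-cu}$.

Let $\Xi$ be the maximum of $1$ and all these variables over a segment of length $M\le L^2$. Then $\Av\Xi^2\lesssim1$.

\subsection{Crossing a segment}

Fix a small $\varepsilon>0$, and let $k$ be the largest index with $L_k\le L^\varepsilon$. Put $M=\lfloor L^2/L_k\rfloor$ and $h=L_k^2$. Let $x_0$ and $x_1$ be two sites on an axis of the bar, a distance $M$ apart.

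Identify the two ends of the segment between them. This gives a torus, and we call the identified cross section the {\it seam}. By Proposition 1, for large $L$ all its sites are $k$-good except with probability $L^{-100}$. Close all terminals of $T_k$ farther than $h$ from the seam. There remain a left and a right {\it collar}, with at most $CL^2h$ terminals in all.

Choose a weight that equals $1$ beyond $h/4$ from the seam, and $e^{-2\ln^3L}$ within $L_k$ of it. Let every $N_u$ be the region beyond $h/2$ from the seam, so that $\eta=0$. Iterating eq.~(\ref{loc}) across the collars gives the bound on $c_{xu}$ required in Lemma 2(c). Lemmas 2 and 3 then show that typically $\cR_\omega$ at most doubles.

Call an edge of the final network {\it heavy} if $c_{xy}\ge L^{-20}$ and both its ends are farther than $L_k$ from the seam. Edges that are not heavy contribute $o(1)$ to $\cE_\omega(f)$ when $|f|\le L$, and $O(L^{-2})$ when $|f|\le1$.

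Let $f$ be the indicator function of the left collar. Let $q=\delta_x-\delta_y$, with $x,y\in N_u$ in different collars. Equation~(\ref{glue}) with $\Gamma=1$ gives $\cE_\omega(f)\gtrsim1$. So some heavy edge joins the two collars.

By a {\it disc} we mean the terminals of one collar, beyond $h/2$ from the seam, that lie within transverse distance $L^{2/3}$ of a given point. Spread a unit charge evenly over a disc, using one terminal for each transverse square of side $L_k$. For the difference $q$ of two such charges in one collar, eq.~(\ref{glue}) in a cube of side $L$ gives $\cR_\omega(q)\lesssim L_kL^{-2/3}$.

Now let $f$ be the number of heavy edges needed to reach a terminal from the first disc, truncated at $L$. Then $\cE_\omega(f)\le CL^2h$. The mean of $f$ on the second disc is therefore
\[
\lesssim(L_kL^{-2/3}\cdot L^2h)^{1/2}=L^{2/3}L_k^{3/2}.
\]
So any two discs of a collar are joined by a path of at most $L^{2/3}L_k^2$ heavy edges.

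In the left collar, use the discs about $x_0$ and about the end of the edge that joins the collars. Do the same on the right with $x_1$. Fill the gaps with nearest neighbor steps, and erase loops. We obtain a chain from $x_0$ to $x_1$ with at most $CL^{2/3}L_k^2$ links. Each link is a heavy edge or a nearest neighbor step.

We now return to the long bar. Let $T$ consist of the collar terminals farther than $L_k/10$ from the seam. It is a stopping set, and the chain does not depend on $v$ on $T$. Use eq.~(\ref{cmp}), with $\chi$ the indicator function of the part of the segment beyond $L_k/5$ from the seam. By eqs.~(\ref{loc}) and (\ref{sub}), on heavy edges $G^T$ of the bar typically differs from the Green function of the torus by a tiny amount. The first inequality in eq.~(\ref{sub}) then gives $\Av_Td(x,y)\le C\ln L$ on each heavy edge.

Add $d$ along the chain. Each nearest neighbor step and each use of the triangle inequality costs at most $\Xi$. On the exceptional events use $d(x_0,x_1)\le2M\Xi$. The result is
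\[
\Av\,d(x_0,x_1)\lesssim L^{2/3}L_k^2,
\]
uniformly in the length of the bar and in the position of the segment.

Finally, join successive segments by the triangle inequality. Each junction has bounded mean cost, so
\[
1/\lambda\lesssim L^{2/3}L_k^2/M\le2L^{-4/3+3\varepsilon}.
\]
Since $\varepsilon$ is arbitrary, eq.~(\ref{main}) follows. \hfill$\square$

\medskip
Equation~(\ref{main}) says that the mean slope of $\ln\Lambda$ against $\ln L$ is asymptotically at least $1/3$. This statement needs no scaling hypothesis. If single parameter scaling holds and $\beta(\ln\Lambda)$ has a limit as $\Lambda\to\infty$, then that limit is at least $1/3$.

\section{Summary and Discussion}

We have proved that a nearest neighbor model in the 3D symplectic class has both a metallic and an insulating phase. With the impurities held fixed, $\Lambda$ diverges as a power of $L$ at small $W$ and tends to zero at large $W$. This is the change of behavior that Ref.~\citen{aso} inferred from the crossing of curves for small widths.

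Kramers degeneracy enters in two places. It fixes the sign of the spin term in eq.~(\ref{gain}), and it makes the norms of Green functions multiply along a bar.

The result has three limitations. First, we need the Lorentzian impurities, although their concentration and width can be arbitrarily small. The undoped Ando and SU(2) models are not covered. Second, the exponent $1/3$ falls short of the metallic limit $\beta\to1$ assumed in Ref.~\citen{aso}. The loss comes from the length of the paths inside the collars. Third, we do not show that there is a single critical disorder, and the estimate $\nu\approx1.37$ remains a numerical result.

\end{document}
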